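\documentclass[a4paper,12pt,reqno,oneside]{amsart}

\usepackage{typearea}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\x{\times}
\def\but{\setminus}
\def\phi{\varphi}
\renewcommand{\:}{\colon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\K{\mathcal{K}}
\def\LL{\mathcal{L}}
\def\HH{\mathcal{H}}
\def\CC{\mathcal{C}}
\def\U{\mathcal{U}}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{A knot that is not isotopic to the unknot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer a 1974 question of D. Rolfsen by exhibiting a wild knot in $S^3$ that cannot be deformed to a PL knot
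through topological embeddings.
Knots fall into continuum many isotopy classes, and each class is meager in the space of all knots.
The obstruction is $2$-adic.
\end{abstract}

\maketitle

\section{Introduction} \label{intro}

By a {\it knot} in a $3$-manifold $M$ (always without boundary) we mean a continuous injection $S^1\to M$, with no
tameness assumed.
An {\it isotopy} is a homotopy through knots; it is not required to be ambient.
A knotted arc of a PL knot can be shrunk to a point by an isotopy, so the PL knots in $S^3$ all lie in the
isotopy class of the unknot.
In 1974 D. Rolfsen asked whether this class contains every knot, and proposed the Bing sling \cite{Bi} as a
possible counterexample \cite{Ro}.

Several results point towards an affirmative answer.
Rolfsen noted that a counterexample cannot pierce a disk.
This is not enough to make one: D. Gillman \cite{Gi} and M. Brin \cite{Br} found knots that pierce no disk and
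are isotopic to the unknot, and Brin's knot is locally indistinguishable from the Bing sling.
By C. Giffen's construction \cite{Gif}, every knot in $S^3$ is $I$-equivalent to the unknot, that is, the two
cobound a topological annulus in $S^3\x I$.
F. Ancel \cite{An} improved this to {\it semi-isotopy}, where the annulus has a level-preserving parametrization
away from one of its boundary circles.

The results in the opposite direction are due to S. Melikhov.
In \cite{Me1} he found a two-component link that is not isotopic to a PL link, and uncountably many
$I$-equivalence classes of such links.
In \cite{Me2}, building on \cite{Me3}, he proved that the Bing sling cannot be taken to a PL knot by certain
restricted isotopies.
These include the isotopies that extend to link homotopies of two-component links of linking number $1$, and those
that pass only through intersections of nested solid tori.
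As explained in \cite{Me2}, general isotopies satisfy neither restriction, and Rolfsen's question is left open there.

\begin{maintheorem} \label{th1}
There is a knot in $S^3$ that is not isotopic to any PL knot.
\end{maintheorem}

Thus for knots isotopy is strictly finer than semi-isotopy and $I$-equivalence.
By adding components we also get links with any number of components that are not isotopic to PL links.

Theorem \ref{th1} describes the rule rather than the exception.
Let $\K(M)$ be the space of knots in $M$ with the topology of uniform convergence.
It is a $G_\delta$ subset of the space of all maps $S^1\to M$, so it admits a complete metric.
Its path components are the isotopy classes.

\begin{maintheorem} \label{th2}
(a) Every ball in a $3$-manifold $M$ contains continuum many knots that are isotopic in $M$ neither to each other
nor to PL knots.

(b) If $M$ is orientable, then every isotopy class is meager in $\K(M)$.
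In particular, a generic knot in $S^3$ is not isotopic to the unknot.
\end{maintheorem}

The knots in (a) are modelled on Bing's.
Fix one of the two-bridge links $\mathfrak b(14,3)$ and $\mathfrak b(18,5)$; these are the Mazur link and the link
that differs from it by the sign of a clasp.
Its components are unknotted and have linking number $\pm1$, so one of them is a knot $P$ of winding number one in
the solid torus $S^1\x D^2$ complementary to the other.
Let $P_r\subset S^1\x D^2$ be the preimage of $P$ under the $r$-fold covering.
A pair $(T,T')$ of smooth solid tori has {\it type $r$} if it is diffeomorphic to the pair formed by $S^1\x D^2$ and
a tubular neighborhood of $P_r$.
A {\it sling of type $(r_1,r_2,\dots)$} is a knot $K$ whose image is the intersection of solid tori
$T_1\supset T_2\supset\dots$, where $(T_i,T_{i+1})$ has type $r_i$.
We write $n_K(r)$ for the number of indices $i$ with $r_i=r$.

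Let us call two functions with values in $\{0,1,\dots,\infty\}$ {\it equivalent} if each is bounded above by the
other plus a finite constant.

\begin{maintheorem} \label{th3}
If slings $K$ and $K'$ are isotopic, then $n_K$ and $n_{K'}$ are equivalent.
If a sling $K$ is isotopic to a PL knot, then $n_K$ is bounded.
\end{maintheorem}

Slings with unbounded $n_K$ are constructed in \S\ref{realization}.
We stress that Theorem \ref{th3} gives no information when the $r_i$ strictly increase, as they do in the customary
pictures of the Bing sling.
Our invariant vanishes on such slings, and we do not know whether they are isotopic to the unknot.

Let $\Z_2\subset\Q_2$ be the $2$-adic integers and the $2$-adic numbers, and let $\Omega=2\Z_2\but\{0\}$.
Everything above is deduced from the following.

\begin{maintheorem} \label{th4}
To each knot $K$ in a $3$-manifold there corresponds an equivalence class $\mu(K)$ of functions
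$\Omega\to\{0,1,\dots,\infty\}$, defined in \S\ref{invariants}, such that:

(a) $\mu$ is an invariant of isotopy;

(b) if $K$ is a PL knot, then $\mu(K)$ is the class of the zero function.
\end{maintheorem}

Our starting point is the approach of \cite{Me1} and \cite{Me2}, where a wild knot is studied through Alexander-type
invariants of the link that it forms with an auxiliary curve.
The difficulty identified in \cite{Me2} is that this curve may have to be replaced in the course of an isotopy, and
the effect on the invariants, which are power series, is hard to control.
We replace the curve by a map $\phi$ from a neighborhood $N$ of $K$ to the circle.
Instead of a power series we record, for each $x\in\Omega$, the dimension of a cohomology group of $N\but K$ with
monodromy $x$ along $K$ and $-1$ around $K$.
A change of $(N,\phi)$ adds or removes only a finite complex, so it changes all these dimensions by a bounded amount,
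however wild $K$ may be.
The dimensions themselves are preserved by isotopies within $N$, provided that the cochains are subject to
a $2$-adic growth condition near $K$.

The algebra in \S\ref{cochains} combines familiar devices: the exact sequence of an infinite cyclic covering
\cite{Mi}, completion towards one of its ends as in Novikov's theory \cite{No}, and the passage from homology
modulo $p$ to twisted homology, as for prime power coverings in \cite{CG}.
The argument was also guided by the analogy with eigenvalues of completely continuous $p$-adic operators \cite{Se}.
No results of \cite{Me1}, \cite{Me2} or \cite{Me3} are used in the proofs.

\section{Cochains} \label{cochains}

Throughout, $S^1=\R/\Z$, $\F_2$ is the field with two elements, and $v$ is the $2$-adic valuation.
Chains and cochains are singular unless stated otherwise.

A {\it marked space} is a space $X$ with a map $\phi\:X\to S^1$ and a class $\lambda\in H^1(X;\F_2)$.
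Subspaces are marked by restriction.
Let $\LL$ be the local system of free $\Z_2$-modules of rank one on $X$ whose monodromy along a loop $\gamma$ is
$(-1)^{\lambda(\gamma)}$.
It is self-dual, and $\LL/2\LL$ is the constant system $\F_2$.
Consider the infinite cyclic covering
\[\tilde X=\{(p,r)\in X\x\R\mid \phi(p)=r\bmod 1\}\]
with the {\it height} $h(p,r)=r$ and the deck transformation $\tau(p,r)=(p,r-1)$.
We denote the pullback of $\LL$ to $\tilde X$ by the same letter, and put $X_r=\{h<r\}\subset\tilde X$.

For $A\subset X$ and $x\in\Omega$ let
\[C^*(X,A;x)=\{c\in C^*(\tilde X,\tilde A;\,\LL\otimes\Q_2)\mid\tau^*c=xc\}.\]
Its cohomology $H^*(X,A;x)$ is the ordinary cohomology of $(X,A)$ with coefficients in the rank one local system
over $\Q_2$ with monodromy $(-1)^{\lambda(\gamma)}x^{\deg\phi\gamma}$.

We call $c\in C^*(X,A;x)$ {\it tempered} if there is a $k$ such that $2^kc$ takes values in $\LL$ on all singular
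simplexes of $X_0$.
Since $\tau^*c=xc$, any $X_r$ can be used here in place of $X_0$.
The tempered cochains form a subcomplex $\CC^*(X,A;x)$, whose cohomology we denote by $\HH^*(X,A;x)$.
Three properties follow directly from the definition.
\begin{enumerate}
\item There is a long exact sequence of the pair $(X,A)$ for $\HH^*$, since the extension by zero of a tempered
cochain is tempered.
\item $\HH^*$ does not change if $\phi$ is replaced by $\phi+g$, where $g\:X\to\R$ is continuous and bounded.
Indeed, $(p,r)\mapsto(p,r+g(p))$ identifies the two coverings and changes heights by a bounded amount.
\item Let $\bar\phi\in H^1(X;\F_2)$ be the class of $\phi$ modulo $2$.
Replacing $\lambda$ by $\lambda+\bar\phi$ has the same effect on $\HH^*$ and $H^*$ as replacing $x$ by $-x$.
Indeed, the two local systems become isomorphic over $\tilde X$, by an isomorphism that anticommutes with $\tau$.
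\end{enumerate}

A {\it half} of $\tilde X$ is a subset $Z$ such that $\tau(Z)\subset Z$ and $X_r\subset Z\subset X_{r'}$ for some $r$
and $r'$.
For instance, $X_0$ is a half.

\begin{lemma} \label{wang}
Let $Z$ be a half of $\tilde X$, and let $C^*=C^*(Z,Z\cap\tilde A;\,\LL)$.
Then the following sequence of complexes is exact:
\[0\longrightarrow\CC^*(X,A;x)\longrightarrow C^*\otimes\Q_2\xrightarrow{\ \tau^*-x\ }C^*\otimes\Q_2
\longrightarrow 0.\]
\end{lemma}

\begin{proof}
The elements of $C^*\otimes\Q_2$ are the cochains on $Z$ with bounded denominators.
Every singular simplex of $\tilde X$ is carried into $Z$ by a power of $\tau$.
So an element of the kernel of $\tau^*-x$ extends uniquely to a tempered cochain, and every tempered cochain arises
in this way.

Define $\rho\:C^q\to C^q$ by $(\rho c)(\sigma)=c(\tau^{-1}\sigma)$ if $\sigma$ lies in $\tau(Z)$, and
$(\rho c)(\sigma)=0$ otherwise.
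Then $(\tau^*-x)\rho=1-x\rho$.
This operator is invertible, because $x\in2\Z_2$ and $C^q$, being a product of copies of $\Z_2$, is $2$-adically
complete.
Hence $\tau^*-x$ is onto.
\end{proof}

By the five lemma, an inclusion of marked pairs that induces an isomorphism on $H^*(X_0,A_0;\LL)$ also induces one on
$\HH^*$.
This gives

\begin{corollary} \label{excision}
(a) If the closure of $Y$ lies in the interior of $A$, then $\HH^*(X,A;x)\simeq\HH^*(X\but Y,A\but Y;x)$.

(b) If $X=Y\x J$, where $J$ is an interval and $\phi$ does not depend on the second coordinate, then
$\HH^*(X;x)\simeq\HH^*(Y;x)$.
\end{corollary}

\begin{lemma} \label{finite}
If $(X,A)$ is a compact polyhedral pair, then $\HH^*(X,A;x)\to H^*(X,A;x)$ is an isomorphism.
\end{lemma}

\begin{proof}
Triangulate $(X,A)$, order the vertices, and lift the triangulation to $\tilde X$.
The union $Z$ of the closed simplexes contained in $X_0$ is a half.
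Lemma \ref{wang} holds for simplicial cochains as well, with the same proof.
Restriction from singular to simplicial cochains maps the one exact sequence to the other.
It is a quasi-isomorphism on the second and third terms, hence also on the first.
But every simplicial cochain with $\tau^*c=xc$ is tempered, because the simplexes of $Z$ form finitely many orbits
under the non-negative powers of $\tau$, and $x\in\Z_2$.
So the first term of the simplicial sequence computes $H^*(X,A;x)$.
\end{proof}

The next lemma is the reason for working $2$-adically.

\begin{lemma} \label{vanishing}
Let $n>v(x)$ be an integer.
Suppose that for every $r\in\R$ the inclusion $(X_r,A_r)\to(X_{r+1/n},A_{r+1/n})$ induces the zero map on
$H_*(-;\F_2)$.
Then $\HH^*(X,A;x)=0$.
\end{lemma}

\begin{proof}
Let $D_r=C_*(X_r,A_r;\LL)$.
This is a complex of free $\Z_2$-modules, and $D_r/2D_r=C_*(X_r,A_r;\F_2)$.
A chain map over a field that is zero on homology is null-homotopic.
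So the inclusion $i\:D_r\to D_{r+1/n}$ is null-homotopic modulo $2$.
Lifting the homotopy to a map $\eta$ of free modules, we get $i-\partial\eta-\eta\partial=2j$ for some $j$.
This $j$ is a chain map, since the modules have no torsion.

The map $D_0\to D_0$ induced by $\tau$ is the composition of an isomorphism $D_0\to D_{-1}$ and $n$ such inclusions.
Therefore it is homotopic to $2^n$ times a chain map.
Dualizing, we find that $\tau^*$ on $C^*=C^*(X_0,A_0;\LL)$ is homotopic to $2^nf$ for some cochain map $f$.
Hence $\tau^*-x$ is homotopic to
\[-x\big(1-2^nx^{-1}f\big).\]
Since $2^nx^{-1}\in2\Z_2$ and $C^*$ is $2$-adically complete, the expression in brackets is an automorphism of $C^*$.
So $\tau^*-x$ is bijective on the cohomology of $C^*\otimes\Q_2$, and it remains to apply Lemma \ref{wang}.
\end{proof}

\section{Invariants} \label{invariants}

From now on, homology and cohomology with unspecified coefficients are taken over $\F_2$, and $H^*_c$ is \v Cech
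cohomology with compact supports.
We use Alexander duality in the following form (see \cite[VIII.7]{Do}).
If $W$ is an $n$-manifold and $C$ is a closed subset missing $\partial W$, then
\begin{equation} \label{duality}
H_q(W,W\but C)\simeq H_c^{n-q}(C).
\end{equation}
Under this isomorphism, shrinking $C$ corresponds to restriction, and the inclusion of an open subset of $W$
corresponds to extension by zero.
By attaching an open collar one gets the version $H_q(W,\partial W)\simeq H_c^{n-q}(W)$, with the same naturality.

We fix a smooth structure on $M$.
Every PL knot is isotopic to a smooth one, so we may work with smooth knots instead.
A knot and its image are denoted by the same letter.
A {\it neighborhood} of a knot $K$ will be a compact smooth $3$-submanifold $N\subset M$ with $K\subset\Int N$.
By (\ref{duality}), $H^2(N,N\but K)\simeq\F_2$, and by excision this group does not depend on $N$.
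By the continuity of \v Cech cohomology, the direct limit of the cohomology of the neighborhoods of $K$, with any
constant coefficients, is the cohomology of the circle $K$.

A {\it marking} of $K$ is a triple $(N,\phi,\lambda)$, where
\begin{itemize}
\item $N$ is a neighborhood of $K$;
\item $\phi\:N\to S^1$ is a map such that $\phi\circ K$ has degree $1$;
\item $\lambda\in H^1(N\but K)$ does not extend over $N$; equivalently, its coboundary
$\delta\lambda\in H^2(N,N\but K)$ is nonzero.
\end{itemize}
A marking restricts to a marking on any smaller neighborhood.
Markings exist: $K^{-1}\:K\to S^1$ extends over some $N$, and if $N$ is small enough, the generator of
$H^2(N,N\but K)$ maps to zero in $H^2(N)$, by continuity.%
\footnote{If $M=S^3$, one can take for $\lambda$ the linking number with $K$ modulo $2$.}

A marking makes $N\but K$ into a marked space.
Its {\it multiplicity function} is
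\[m(x)=\dim\HH^1(N\but K;x)+\dim\HH^1(N\but K;-x),\qquad x\in\Omega,\]
and $\mu(K)$ is defined as the equivalence class of $m$.

\begin{lemma} \label{shell}
Let $(N,\phi,\lambda)$ be a marking of $K$, let $N'\subset\Int N$ be a neighborhood of $K$, and let
$E=N\but\Int N'$.
Then the natural map $\HH^*(N\but K,\,N'\but K;\,x)\to H^*(E,\partial N';x)$ is an isomorphism.
In particular, the dimensions of these groups are bounded independently of $x$.
\end{lemma}

\begin{proof}
Choose a neighborhood $N''\subset\Int N'$ of $K$.
By Corollary \ref{excision}(a) and Lemma \ref{finite}, the left side is isomorphic to
$H^*(N\but\Int N'',\,N'\but\Int N'';\,x)$, which is $H^*(E,\partial N';x)$ by ordinary excision.
The dimensions do not exceed the number of simplexes in a triangulation of $E$.
\end{proof}

\begin{lemma} \label{independence}
$\mu(K)$ does not depend on the marking.
\end{lemma}

\begin{proof}
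By Lemma \ref{shell} and the exact sequence of the pair $(N\but K,\,N'\but K)$, restricting a marking to a smaller
neighborhood replaces $m$ by an equivalent function.
So it suffices to compare markings $(N,\phi,\lambda)$ and $(N,\phi',\lambda')$ with the same $N$, which we are free to
shrink.
Since $\delta\lambda=\delta\lambda'$, the class $\lambda'-\lambda$ extends over $N$.
By continuity, after shrinking $N$ we may assume that this extension is $0$ or $\bar\phi$, and also that
$\phi'-\phi$ lifts to a map $N\to\R$.
The lift is bounded, since $N$ is compact.
By properties (2) and (3) of \S\ref{cochains} the two multiplicity functions now coincide.
\end{proof}

\begin{theorem} \label{track}
Let $K_u$, $u\in[0,1]$, be an isotopy in $\Int N$, and let $(N,\phi,\lambda_0)$ be a marking of $K_0$.
Then $K_1$ has a marking $(N,\phi,\lambda_1)$ such that $\HH^*(N\but K_0;x)\simeq\HH^*(N\but K_1;x)$ for all
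$x\in\Omega$.
\end{theorem}

\begin{proof}
Given an interval $[a,b]\subset[0,1]$, write $\bar u$ for the point of $[a,b]$ nearest to $u\in\R$, and put
\begin{gather*}
S=\{(K_{\bar u}(\theta),u)\mid\theta\in S^1,\ u\in\R\},\qquad X=(N\x\R)\but S,\\
A=(N\but K_a)\x(-\infty,a),\qquad B=(N\but K_b)\x(b,\infty).
\end{gather*}

{\it Step 1: duality.}
Let $U$ be an open subset of a covering space of $N$.
Let $X(U)$ and $A(U)$ be the preimages of $X$ and $A$ in $U\x\R$, and let $\Sigma(U)$ be the preimage of $S$ in
$U\x[a,\infty)$.
We claim that
\begin{equation} \label{trackduality}
H_q\big(X(U),A(U)\big)\simeq H_c^{3-q}\big(\Sigma(U)\big),
\end{equation}
naturally with respect to inclusions of the sets $U$.
Removing the boundary of the manifold $U$ changes neither side, so we may assume that $\partial U$ is empty.
Then (\ref{duality}), applied to the $4$-manifold $X(U)$, identifies the left side with
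$H_c^{4-q}\big((U\x[a,\infty))\but\Sigma(U)\big)$.
The product of a locally compact space with $[a,\infty)$ has trivial $H^*_c$.
So the coboundary map of the pair $\big(U\x[a,\infty),\,\Sigma(U)\big)$ is an isomorphism, which proves
(\ref{trackduality}).

{\it Step 2: the classes $\lambda_u$.}
For $U=N$ we have $\Sigma(U)\cong S^1\x[a,\infty)$.
Hence $H^*(X)\to H^*(A)$ is an isomorphism, and by symmetry so is $H^*(X)\to H^*(B)$.
Taking $[a,b]=[0,1]$, we see that $\lambda_0$ extends uniquely to a class $\lambda$ on the corresponding space $X$.
Let $\lambda_u$ be its restriction to the slice $(N\but K_u)\x\{u\}$.
If $\lambda_1$ extended over $N$, then $\lambda$ would be a pullback from $N$, and so would $\lambda_0$.
Also, $\phi\circ K_1$ is homotopic to $\phi\circ K_0$.
Thus $(N,\phi,\lambda_1)$ is a marking of $K_1$.

For an arbitrary $[a,b]$, we mark $X$ by the map $(p,u)\mapsto\phi(p)$ and by the pullback of $\lambda$ under
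$(p,u)\mapsto(p,\bar u)$.
By Corollary \ref{excision}(b), $\HH^*(A;x)\simeq\HH^*(N\but K_a;x)$ and $\HH^*(B;x)\simeq\HH^*(N\but K_b;x)$,
where $N\but K_u$ is marked by $\phi$ and $\lambda_u$.

{\it Step 3: short intervals.}
Fix $x\in\Omega$ and an integer $n>v(x)$.
Let $\tilde N$ be the covering of $N$ determined by $\phi$.
Lift the isotopy to a continuous family of maps $\tilde K_u\:\R\to\tilde N$.
Since $\phi\circ K_u$ has degree $1$, each $\tilde K_u$ is a homeomorphism onto the full preimage of $K_u$, and the
function $h_u=h\circ\tilde K_u$ satisfies $h_u(\theta+1)=h_u(\theta)+1$.
By uniform continuity, $[0,1]$ can be divided into finitely many intervals $[a,b]$ such that
\begin{equation} \label{short}
|h_u(\theta)-h_{u'}(\theta)|<\tfrac1{2n}\qquad\text{for all }\theta\in\R\text{ and }u,u'\in[a,b].
\end{equation}

Consider one of these intervals.
We have $(X_r,A_r)=\big(X(N_r),A(N_r)\big)$, where $N_r=\{h<r\}\subset\tilde N$.
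The parametrization of $S$ identifies $\Sigma(N_r)$ with
\[O_r=\{(\theta,u)\in\R\x[a,\infty)\mid h_{\bar u}(\theta)<r\}.\]
Let $\alpha=\{\theta\in\R\mid h_a(\theta)<r+\frac1{2n}\}$.
By (\ref{short}) we have inclusions of open sets
\begin{equation} \label{sandwich}
O_r\subset\alpha\x[a,\infty)\subset O_{r+1/n}.
\end{equation}
The middle set has trivial $H_c^*$, so $H_c^*(O_r)\to H_c^*(O_{r+1/n})$ is zero.
By (\ref{trackduality}), the pair $(X,A)$ satisfies the hypothesis of Lemma \ref{vanishing}.
Therefore $\HH^*(X;x)\simeq\HH^*(A;x)$, and by symmetry $\HH^*(X;x)\simeq\HH^*(B;x)$.

Thus $\HH^*(N\but K_a;x)\simeq\HH^*(N\but K_b;x)$ for each interval of the subdivision, and the theorem follows.
(The subdivision depends on $x$, but $\lambda_1$ does not.)
\end{proof}

\begin{remark}
In (\ref{sandwich}) we used that the track $S$ has a level-preserving parametrization which is continuous on the
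whole closed time interval.
This is what an $I$-equivalence or a semi-isotopy fails to provide.
\end{remark}

\begin{lemma} \label{torus}
Let $(N,\phi,\lambda)$ be a marking of $K$ in which $N$ is a disk bundle over the circle.
Then $\lambda$ takes the value $1$ on the meridian of $N$, and $H^*(\partial N;x)=\HH^*(\partial N;x)=0$ for all
$x\in\Omega$.
\end{lemma}

\begin{proof}
Since $\phi\circ K$ has degree $1$, the restriction $H^1(N)\to H^1(K)$ is an isomorphism.
By duality so is $H_2(N,\partial N)\to H_2(N,N\but K)$.
Hence a meridian disk generates the latter group, and $\lambda$ is nonzero on its boundary.
The map $\phi$ has degree $0$ on the meridian.
So the monodromy along the fibers of the circle bundle $\partial N\to S^1$ is $-1$.
The twisted cohomology of these fibers over $\Q_2$ vanishes, and therefore so does that of $\partial N$.
For $\HH^*$ use Lemma \ref{finite}.
\end{proof}

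\begin{proof}[Proof of Theorem \ref{th4}]
(a) Let $K_u$ be an isotopy.
Given $u_0$, choose a marking $(N,\phi,\lambda)$ of $K_{u_0}$.
For $u$ close to $u_0$ the knots $K_u$ stay in $\Int N$, so $\mu(K_u)=\mu(K_{u_0})$ by Theorem \ref{track} and
Lemma \ref{independence}.
Thus $\mu(K_u)$ is locally constant in $u$, and hence constant.

(b) By (a) we may assume that $K$ is smooth.
Let $N$ be its tubular neighborhood and $\phi$ the bundle projection.
Since $H^2(N)=0$, there is a marking $(N,\phi,\lambda)$.
We have $N\but K=\partial N\x[0,1)$, so $m=0$ by Corollary \ref{excision}(b) and Lemma \ref{torus}.
\end{proof}

\section{Realization} \label{realization}

Let us say that a solid torus $T$ {\it carries} $K$ if it is a neighborhood of $K$ and $K$ represents a generator of
$H_1(T;\Z)$.
Then $K$ has a marking $(T,\phi,\lambda)$, in which $\phi$ is unique up to homotopy and $\lambda$ is unique up to
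adding $\bar\phi$.
So the multiplicity function depends only on $T$ and $K$; we denote it by $m(T,K;x)$.
If $T'\subset\Int T$ also carries $K$, we put
\[e(T,T';x)=\dim H^1(E;x)+\dim H^1(E;-x),\qquad\text{where }E=T\but\Int T'.\]
The group $H_1(E;\Z)$ is freely generated by a meridian and a longitude of $T$.
The monodromy along the meridian is $-1$ by Lemma \ref{torus}, and along a positively oriented longitude it is $\pm x$.
So $e(T,T';x)$ depends only on the pair $(T,T')$ and on the generator of $H_1(T;\Z)$.
It is bounded independently of $x$, since $E$ is a compact polyhedron.

\begin{lemma} \label{additivity}
(a) If $T$ and $T'\subset\Int T$ carry $K$, then \[m(T,K;x)=e(T,T';x)+m(T',K;x).\]

(b) If $K$ is the intersection of solid tori $T_i$ that carry it, where $T_{i+1}\subset\Int T_i$, then
\[m(T_1,K;x)=\sum_{i=1}^\infty e(T_i,T_{i+1};x).\]
\end{lemma}

\begin{proof}
(a) By Lemmas \ref{shell} and \ref{torus}, the composition
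\[\HH^q(T\but K,\,T'\but K;\,x)\to\HH^q(T\but K;x)\to H^q(E;x)\]
is an isomorphism for every $q$.
So the first map is injective for every $q$, and the exact sequence of the pair breaks up into short exact sequences
\[0\to H^q(E;x)\to\HH^q(T\but K;x)\to\HH^q(T'\but K;x)\to0.\]

(b) The inequality $\ge$ follows from (a).
Let $X=T_1\but K$.
It is the union of the pieces $E_i=T_i\but\Int T_{i+1}$, glued along tori with trivial twisted cohomology.
Hence $H^1(X;x)\simeq\prod_iH^1(E_i;x)$, and it suffices to show that $\HH^1(X;x)\to H^1(X;x)$ is injective.

We may assume that $\phi$ is the projection of $T_1=S^1\x D^2$.
Then $X_0$ is the complement of the preimage of $K$ in $(-\infty,0)\x D^2$.
It is path-connected by (\ref{duality}), and it contains a lift of a meridian of $T_1$.
So every $p\in X_0$ is the base point of a loop $\gamma$ in $X_0$ along which $\LL$ has monodromy $-1$.
Suppose that $c=\delta b$, where $c$ is tempered and $b\in C^0(X;x)$.
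Regarding $\gamma$ as a singular $1$-simplex, we get $c(\gamma)=\pm2b(p)$.
Thus $b$ is tempered as well.
\end{proof}

We now turn to the knot $P\subset S^1\x D^2$ fixed in \S\ref{intro}.

\begin{lemma} \label{mazur}
There is a $\xi\in\Z_2$ with $v(\xi)=1$ such that for every pair $(T,T')$ of type $r$ and every $x\in\Omega$,
\[e(T,T';x)=\begin{cases}1&\text{if }x=\pm\xi^r,\\0&\text{otherwise.}\end{cases}\]
For the link $\mathfrak b(18,5)$ one has $\xi=2$.
\end{lemma}

\begin{proof}
The group of the two-bridge link $\mathfrak b(\alpha,\beta)$, where $\alpha$ is even, has the presentation
\[\langle a,b\mid aw=wa\rangle,\qquad w=b^{\epsilon_1}a^{\epsilon_2}b^{\epsilon_3}\cdots b^{\epsilon_{\alpha-1}},
\qquad\epsilon_i=(-1)^{\lfloor i\beta/\alpha\rfloor}.\]
Here $a$ and $b$ are meridians of the two components, and the linking number is, up to sign, the exponent sum of $b$
in $w$ (see \cite[Chapter 12]{BZ}).
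For $\mathfrak b(14,3)$ and $\mathfrak b(18,5)$, respectively,
\begin{align*}
w&=baba\cdot b^{-1}a^{-1}b^{-1}a^{-1}b^{-1}\cdot abab,\\
w&=bab\cdot a^{-1}b^{-1}a^{-1}b^{-1}\cdot aba\cdot b^{-1}a^{-1}b^{-1}a^{-1}\cdot bab.
\end{align*}
The exterior $E$ of the link is the exterior of $P$ in $S^1\x D^2$.
We take $a$ to be the meridian of $P$; two-bridge links are symmetric, so this choice is immaterial.
Then $a^{\pm1}$ is homologous in $E$ to the meridian of the solid torus, and $b$ is a longitude.

For a nonzero $y$ in the algebraic closure $\bar\Q_2$, let $L_y$ be the local system on $E$ on which $a$ acts by
$-1$ and $b$ by $y$.
Since $a$ acts by $-1$, each class in $H^1(E;L_y)$ is represented by a unique crossed homomorphism $c$ with $c(a)=0$.
The relation $aw=wa$ then reads $-c(w)=c(w)$.
Now $c(w)=p(y)\,c(b)$, where $p(y)$ is the Fox derivative $\partial w/\partial b$ evaluated at $a=-1$, $b=y$.
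Listing one term for each letter $b^{\pm1}$, we get, respectively,
\begin{align*}
p(y)&=1-y-y+1-y^{-1}-y^{-1}+1=3-2y-2y^{-1},\\
p(y)&=1-y-y+1+1+1-y^{-1}-y^{-1}+1=5-2y-2y^{-1}.
\end{align*}
So $\dim H^1(E;L_y)$ is $1$ if $p(y)=0$, and $0$ otherwise.
In both cases the roots of $p$ are $\xi$ and $\xi^{-1}$ for some $\xi\in\Z_2$ with $v(\xi)=1$.
In the first case this follows from Hensel's lemma, and in the second case $\xi=2$.
As $p(y)=p(y^{-1})$, the orientation of the longitude does not matter.

The exterior $E_r$ of $P_r$ is the $r$-fold cyclic covering of $E$.
Mark it so that $\lambda$ is the pullback of the class with $\lambda(a)=1$ and $\lambda(b)=0$.
The direct image of the local system with parameter $x$ splits over $\bar\Q_2$ into the sum of the $L_y$ with
$y^r=x$.
Hence $\dim H^1(E_r;x)$ is the number of roots $y$ of $p$ such that $y^r=x$.
For $x\in\Omega$ this is $1$ if $x=\xi^r$, and $0$ otherwise, because $\xi^{-r}\notin\Z_2$.
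\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $K=\bigcap T_i$ be a sling.
The restriction maps $H^1(T_i;\Z)\to H^1(T_{i+1};\Z)$ are isomorphisms, so by continuity each $T_i$ carries $K$.
By Lemmas \ref{additivity}(b) and \ref{mazur}, $m(T_1,K;\pm\xi^r)=n_K(r)$ for all $r\ge1$, and $m(T_1,K;x)=0$ for all
other $x$.
Now apply Theorem \ref{th4}.
\end{proof}

It remains to see that a type can be repeated many times without preventing the intersection from being a knot.

\begin{lemma} \label{block}
Let $J$ be a smooth knot with orientable normal bundle.
Let $O\subset M$ be an open set containing its image, let $\U$ be a neighborhood of $J$ in $\K(M)$, and let $k\ge1$.
Then $J$ has a tubular neighborhood $T_0\subset O$ with the following property.
For all sufficiently large $r$ there are solid tori $T_0\supset T_1\supset\dots\supset T_k$ such that each
$(T_{i-1},T_i)$ has type $r$, and $T_k$ is a tubular neighborhood of a smooth knot in $\U$.
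\end{lemma}

\begin{proof}
Choose solid tori $S^1\x D^2=V_0\supset V_1\supset\dots\supset V_k$ such that each $(V_{i-1},V_i)$ has type $1$.
The core of $V_k$ has winding number one, so it can be parametrized as
$\theta\mapsto\big(\theta+f(\theta),\,g(\theta)\big)$, where $f\:S^1\to\R$ and $g\:S^1\to D^2$.
The $r$-fold covering of $V_0$ restricts to the connected $r$-fold covering of each $V_i$.
So the preimages $T_i$ of the $V_i$ form pairs of type $r$, and the core of $T_k$ is
\[\theta\mapsto\big(\theta+f(r\theta)/r,\ g(r\theta)\big).\]
Identify $S^1\x D^2$ with a tubular neighborhood $T_0\subset O$ of $J$, so that $(\theta,0)$ corresponds to $J(\theta)$.
If $T_0$ is thin enough and $r$ is large enough, then this core lies in $\U$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}(a)]
Fix a complete metric on $\K(M)$, a smooth knot $J_\varnothing$ in the interior of the given ball, and a tubular
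neighborhood of $J_\varnothing$ in the ball.
We construct integers $R_1<R_2<\dots$ and, for each finite sequence $\epsilon$ of $1$'s and $2$'s, a smooth knot
$J_\epsilon$ with a finite chain of solid tori, the last of which is a tubular neighborhood of $J_\epsilon$.

Suppose this is done for the sequences of length $j-1$.
For each such $\epsilon$ and each $\epsilon_j\in\{1,2\}$, apply Lemma \ref{block} to $J_\epsilon$ with $k=j\epsilon_j$.
Take for $\U$ the ball of radius $2^{-j}$ about $J_\epsilon$, and for $O$ the set of points of the interior of the last
solid torus that are within distance $2^{-j}$ of the image of $J_\epsilon$.
There are finitely many applications, so some $r=R_j>R_{j-1}$ is large enough for all of them.
Replace the last solid torus by the thinner tubular neighborhood $T_0$, which does not change the type of the last pair,
and append $T_1,\dots,T_k$ to the chain.
Let $J_{\epsilon\epsilon_j}$ be the core of $T_k$ given by the lemma.

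For an infinite sequence $\epsilon=(\epsilon_1,\epsilon_2,\dots)$ the knots $J_{\epsilon_1\dots\epsilon_j}$ converge in
$\K(M)$ to a knot $K_\epsilon$.
Each solid torus of the chain is altered at most once, so we also get an infinite chain.
Each of its solid tori contains all but finitely many of the knots $J_{\epsilon_1\dots\epsilon_j}$, and hence contains
$K_\epsilon$.
By the choice of the sets $O$, their intersection is exactly $K_\epsilon$.
Thus $K_\epsilon$ is a sling with $n_{K_\epsilon}(R_j)=j\epsilon_j$.

By Theorem \ref{th3}, no $K_\epsilon$ is isotopic to a PL knot, and $K_\epsilon$ is not isotopic to $K_{\epsilon'}$ if
$\epsilon$ and $\epsilon'$ differ in infinitely many places.
There are continuum many sequences any two of which differ in infinitely many places.
\end{proof}

\section{Genericity} \label{genericity}

Lemma \ref{additivity}(a) shows that lower bounds for multiplicities persist under small perturbations of a smooth
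knot.
For Theorem \ref{th2}(b) we also need an upper bound with this property.

\begin{lemma} \label{tail}
Let $T=S^1\x D^2$ and $x\in\Omega$.
Then $m(T,K;x)=0$ for every knot $K$ that is sufficiently close to the core $\theta\mapsto(\theta,0)$.
\end{lemma}

\begin{proof}
Let $\phi$ be the projection, and fix an integer $n>v(x)$.
If $K$ is close enough to the core, it has a lift $\tilde K\:\R\to\R\x D^2$ with
$|h\tilde K(\theta)-\theta|<\frac1{2n}$ for all $\theta$.
Let $X=T\but K$ and $A=\partial T$.
By Lemma \ref{torus} it suffices to show that $\HH^*(X,A;\pm x)=0$, and we check the hypothesis of
Lemma \ref{vanishing}.

Put $U_r=(-\infty,r)\x D^2$ and $O_r=\tilde K^{-1}(U_r)$.
Then $X_r=U_r\but\tilde K(O_r)$ is a $3$-manifold with boundary $A_r$, so $H_q(X_r,A_r)\simeq H_c^{3-q}(X_r)$.
The set $O_r\subset\R$ is a disjoint union of one open ray and some bounded open intervals.
The groups $H_c^*(U_r)$ and $H_c^*(O_r)$ are concentrated in degree $1$.
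The first is $\F_2$, and the second has one summand $\F_2$ for each component of $O_r$.
The proper map $h\tilde K\:O_r\to(-\infty,r)$ has degree $1$ on the ray.
It has degree $0$ on each bounded interval, since it tends to $r$ at both ends.
So the restriction $H_c^1(U_r)\to H_c^1(O_r)$ is an isomorphism onto the summand of the ray.
Consequently $H_c^*(X_r)$ is concentrated in degree $2$, where it is naturally the quotient of $H_c^1(O_r)$ by this
summand.

Finally, $O_r\subset(-\infty,r+\frac1{2n})\subset O_{r+1/n}$.
So all of $O_r$ lies in the ray of $O_{r+1/n}$, and $H_c^*(X_r)\to H_c^*(X_{r+1/n})$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}(b)]
We first show that the set of pairs of isotopic knots is meager in $\K(M)\x\K(M)$.
For a solid torus $T\subset M$ let $\K_T$ be the open set of knots carried by $T$.
Smooth knots are dense in $\K(M)$, and their tubular neighborhoods are solid tori, since $M$ is orientable.
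As $\K(M)$ is second countable, countably many of the sets $\K_T\x\K_{T'}$ cover a dense open subset of
$\K(M)\x\K(M)$.
So it suffices to work in one of them.

For $k\ge1$ let $W_k$ be the set of pairs $(K,K')\in\K_T\x\K_{T'}$ such that for some $x\in\Omega$
\[m(T',K';x)<\infty\quad\text{and}\quad m(T,K;x)\ge m(T',K';x)+k.\]
We claim that the interior of $W_k$ is dense in $\K_T\x\K_{T'}$.
Let $(J,J')\in\K_T\x\K_{T'}$ be a pair of smooth knots.
Choose a tubular neighborhood $V\subset\Int T'$ of $J'$ and an integer $C$ with $e(T',V;x)\le C$ for all $x$.
By Lemma \ref{block} there are an $r$ and solid tori $T_0\supset\dots\supset T_{k+C}$ in $\Int T$, forming pairs of
type $r$, such that the core $J_1$ of the last one is as close to $J$ as we wish.
Every knot $K$ near $J_1$ is carried by $T$ and by all the $T_i$.
By Lemmas \ref{additivity}(a) and \ref{mazur}, it satisfies $m(T,K;\xi^r)\ge k+C$.
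By Lemmas \ref{additivity}(a) and \ref{tail}, every knot $K'$ near $J'$ satisfies $m(T',K';\xi^r)\le C$.
So $(J_1,J')$ lies in the interior of $W_k$, which proves the claim.

Thus $\bigcap_kW_k$ is comeager in $\K_T\x\K_{T'}$.
Every pair in it has $\mu(K)\ne\mu(K')$, and so is not isotopic by Theorem \ref{th4}(a).
Hence the isotopic pairs form a meager set.

By the Kuratowski--Ulam theorem \cite[8.41]{Ke}, a meager subset of a product of two Polish spaces has meager sections
over a comeager set of points.
So the knots whose isotopy class is meager form a comeager set.
A non-meager class would have to meet this set, which is impossible.
\end{proof}

\begin{thebibliography}{Me3}

\bibitem[An]{An} F. D. Ancel, {\it Semi-isotopic knots}, arXiv:2112.13940.

\bibitem[Bi]{Bi} R. H. Bing, {\it A simple closed curve that pierces no disk}, J. Math. Pures Appl. {\bf 35} (1956),
337--343.

\bibitem[Br]{Br} M. Brin, {\it Curves isotopic to tame curves}, in: Continua, Decompositions, Manifolds,
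Univ. Texas Press, Austin, TX, 1983, 163--166.

\bibitem[BZ]{BZ} G. Burde and H. Zieschang, {\it Knots}, 2nd ed., de Gruyter, Berlin, 2003.

\bibitem[CG]{CG} A. J. Casson and C. McA. Gordon, {\it Cobordism of classical knots}, in: \`A la recherche de la
topologie perdue, Progr. Math. {\bf 62}, Birkh\"auser, Boston, 1986, 181--199.

\bibitem[Do]{Do} A. Dold, {\it Lectures on Algebraic Topology}, 2nd ed., Springer, Berlin, 1980.

\bibitem[Gif]{Gif} C. H. Giffen, {\it Disciplining dunce hats in $4$-manifolds}, unpublished manuscript, 1976;
for the case of wild knots see \cite{An} and the appendix of \cite{Me2}.

\bibitem[Gi]{Gi} D. S. Gillman, {\it Sequentially $1$-ULC tori}, Trans. Amer. Math. Soc. {\bf 111} (1964), 449--456.

\bibitem[Ke]{Ke} A. S. Kechris, {\it Classical Descriptive Set Theory}, Springer, New York, 1995.

\bibitem[Me1]{Me1} S. A. Melikhov, {\it Topological isotopy and Cochran's derived invariants}, arXiv:2011.01409.

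\bibitem[Me2]{Me2} S. A. Melikhov, {\it Is every knot isotopic to the unknot?}, arXiv:2406.09365.

\bibitem[Me3]{Me3} S. A. Melikhov, {\it Topological isotopy and finite type invariants}, arXiv:2406.09331.

\bibitem[Mi]{Mi} J. Milnor, {\it Infinite cyclic coverings}, in: Conference on the Topology of Manifolds,
Prindle, Weber \& Schmidt, Boston, 1968, 115--133.

\bibitem[No]{No} S. P. Novikov, {\it Multivalued functions and functionals. An analogue of the Morse theory},
Soviet Math. Dokl. {\bf 24} (1981), 222--226.

\bibitem[Ro]{Ro} D. Rolfsen, {\it Some counterexamples in link theory}, Canadian J. Math. {\bf 26} (1974), 978--984.

\bibitem[Se]{Se} J.-P. Serre, {\it Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques},
Publ. Math. IH\'ES {\bf 12} (1962), 69--85.

\end{thebibliography}

\end{document}
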